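\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dA}{\mathbb A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dF}{\mathbb F}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dR}{\mathbb R}
\newcommand{\dT}{\mathbb T}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fy}{\mathfrak y}
\newcommand{\rH}{\mathrm H}
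\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\ol}{\overline}
\newcommand{\univ}{\mathrm{univ}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Mordell--Weil ranks of semistable abelian varieties of $\mathrm{GL}_2$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a semistable abelian variety $A$ of $\GL_2$-type over $\dQ$, of any dimension, has Mordell--Weil rank at most $24\log N_A$, where $N_A$ is its conductor. A bound of this shape is predicted by the conjecture of Birch and Swinnerton-Dyer. The proof has two parts. First, we show by a patching argument that the multiplicity of a mod $2$ Galois representation in the cohomology of a modular curve is at least exponential in the dimension of its first Galois cohomology, up to local terms. Second, we compare this multiplicity with the Betti number of the curve.
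\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\dQ$ with conductor $N_A$. In this article, we study the inequality
\begin{equation}\label{eq:mestre}
\rank A(\dQ)\leq C\log N_A,
\end{equation}
in which $C$ is required to be an \emph{absolute} constant. It is the analogue for $\dQ$ of the Ogg--Shafarevich bound over function fields. For modular $A$, the explicit formula gives such a bound for the analytic rank \cite{Mes86,Bru95}, so \eqref{eq:mestre} would follow from the conjecture of Birch and Swinnerton-Dyer. Unconditionally, descent gives \eqref{eq:mestre} with a constant that grows at least exponentially with $\dim A$, by Ooe--Top \cite{OT89} and R\'emond \cite[Proposition~5.1]{Rem10}. The loss comes from the class group of a division field, whose degree is not bounded as the dimension grows.

Recall that $A$ is of \emph{$\GL_2$-type} if $\End_\dQ(A)\otimes\dQ$ contains a number field of degree $\dim A$. We prove \eqref{eq:mestre} for all semistable abelian varieties of this type.

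\begin{theorem}\label{th:semistable}
For every semistable abelian variety $A$ of $\GL_2$-type over $\dQ$, we have
\[
\rank A(\dQ)\leq 24\log N_A.
\]
\end{theorem}

Both sides are additive, so the same bound holds for every quotient of $J_0(N)$ with $N$ squarefree. To state a more precise result, we consider the following data:
\begin{itemize}
  \item a newform $f$ of weight two on $\Gamma_0(N)$, with coefficient field $K_f$;
  \item the associated abelian variety $A_f$, and $r(f)\coloneqq\dim_{K_f}A_f(\dQ)\otimes\dQ$, so that $\rank A_f(\dQ)=r(f)\cdot\dim A_f$;
  \item for every embedding $\iota\colon K_f\to\ol\dQ_2$, the semisimple residual representation $\bar\rho_{f,\iota}\colon\Gal(\ol\dQ/\dQ)\to\SL_2(\ol\dF_2)$.
\end{itemize}
We call a mod $2$ representation \emph{admissible} if its restriction to $\Gal(\ol\dQ/\dQ(\zeta_8))$ is absolutely irreducible. Write $\omega(N)$ for the number of primes dividing $N$, and $\omega_2(N)$ for the number of odd primes whose square divides $N$.

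\begin{theorem}\label{th:newform}
Let $f$ be as above.
\begin{enumerate}
  \item Suppose that $\omega_2(N)=0$, or that $\bar\rho_{f,\iota}$ is admissible for some $\iota$. Then
  \[
  r(f)\leq\log_2N+8\,\omega(N)+26.
  \]
  \item In all cases, $r(f)\ll 16^{\omega_2(N)}\log N\log\log N$. In particular, $r(f)\ll_\varepsilon N^\varepsilon$ for every $\varepsilon>0$.
\end{enumerate}
\end{theorem}

The main case of the theorem is a consequence of the following estimate for an exponential moment. Here $\Gamma_S$ is the Galois group of the maximal extension of $\dQ$ unramified outside $6N\infty$.

\begin{theorem}\label{th:moment}
For every $N\geq 1$, we have
\[
\sum_{\bar\rho}2^{\dim\rH^1(\Gamma_S,\bar\rho)}\leq 2^{8\omega(N)+26}N,
\]
where $\bar\rho$ runs over the isomorphism classes of admissible representations of the form $\bar\rho_{f,\iota}$, with $f$ a newform of weight two, trivial character, and level dividing $N$.
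\end{theorem}

The groups in this sum contain the Selmer groups at the primes of $K_f$ above $2$, so the estimate applies to Tate--Shafarevich groups as well. It also gives bounds that do not grow with the level. For instance, if $N$ is prime and $f$ has at least $\delta N$ nonisomorphic admissible reductions, then $r(f)\leq 34+\log_2(1/\delta)$. This may be compared with the bounded average of analytic ranks in prime level, due to Kowalski--Michel \cite{KM99}.

We now describe the method. In characteristic $2$, the Frobenius twist of $\bar\rho$ is a subquotient of $\ad\bar\rho$, so rational points give deformations. This observation is due to Dummigan \cite{Dum06}. He, and later Dummigan--Krishnamoorthy \cite{DK13}, used it to deduce cases of Watkins' conjecture on modular degrees from a hypothetical $2$-adic R=T theorem. Since a zero-dimensional complete intersection of embedding dimension $h$ has length at least $2^h$, an R=T theorem would also show that a large rank forces exponentially many congruent eigenforms.

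We prove this last statement (Theorem \ref{th:multiplicity}) without proving R=T. We patch modules as in \cite{TW95,Dia97}, using ultraproducts as in \cite{Sch18}, but we do not kill the dual Selmer group and we obtain no upper bound on the dimension of a deformation ring. The auxiliary primes serve only to put $h$ members of a system of parameters into the square of the maximal ideal. When $\bar\rho$ is dihedral, this requires primes with unipotent Frobenius. Forms that are Steinberg at these primes then appear, as they do in the work of Allen \cite{All14}, and the modules to be patched may have unbounded rank over the ring of diamond operators. We get around this by replacing the diamond operators with the equations of the unramified locus.

\begin{remark}\label{re:scope}
We use the Fontaine--Mazur conjecture for odd two-dimensional $2$-adic representations, in the form of Theorem \ref{th:fm}. For nonsolvable residual image, this is a published theorem \cite{Tun21}. For dihedral residual image, we rely on the recent preprint \cite{Ope26}.

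We do not prove \eqref{eq:mestre} for all abelian varieties of $\GL_2$-type. Newforms with nontrivial character are not treated. For newforms on $\Gamma_0(N)$ with $\omega_2(N)>0$ and no admissible reduction, we only have Theorem \ref{th:newform}(2).
\end{remark}

Section \ref{ss:2} contains preparations on Galois cohomology, modular curves, and deformation rings. Section \ref{ss:3} contains the patching argument and the lower bound for multiplicities. The three theorems above are deduced in Section \ref{ss:4}.

\subsubsection*{Notations and conventions}

\begin{itemize}
  \item We fix an integer $N\geq 1$. Let $S$ consist of $\infty$ and the primes dividing $6N$, and put $s\coloneqq|S|\leq\omega(N)+3$.
  \item For a number field $F$, let $\Gamma_{F,S}$ be the Galois group of its maximal extension unramified outside the places above $S$, so that $\Gamma_S=\Gamma_{\dQ,S}$. Let $\Gamma'_S\subseteq\Gamma_S$ be the kernel of the $2$-adic cyclotomic character.
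  \item We denote by $k$ a finite subfield of $\ol\dF_2$, and put $\cO\coloneqq W(k)\subseteq\ol\dZ_2$. We write $h^i$ for the dimension of $\rH^i$ over the field of coefficients.
  \item Frobenius elements are arithmetic, and the cyclotomic character has Hodge--Tate weight $1$.
  \item For a $2\times 2$ matrix $X$, put $\disc X\coloneqq(\tr X)^2-4\det X$.
  \item The maximal ideal of a local ring $T$ is denoted by $\fm_T$. Constants implied by $\ll$ are absolute unless indicated by a subscript.
\end{itemize}

\section{Preparation}\label{ss:2}

In this section and the next, we fix an admissible representation $\bar\rho\colon\Gamma_S\to\SL_2(k)$.

\subsection{Galois cohomology}

In this subsection, we pass from the cohomology of $\bar\rho$ to linear functionals defined by elements of the Galois group. Let $\ad$ be the space of $2\times2$ matrices over $k$, on which $\Gamma_S$ acts by conjugation through $\bar\rho$. Let $\ad^0$ be the subspace of matrices of trace zero. It contains the scalars $k$.

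\begin{lem}\label{le:irreducible}
The restriction of $\bar\rho$ to $\Gamma'_S$ is absolutely irreducible.
\end{lem}

\begin{proof}
Otherwise, by Clifford's theorem, the restriction is of the form $\chi\oplus\chi^{-1}$ over $\ol k$. If $\chi\neq\chi^{-1}$, then $\bar\rho$ is induced from a quadratic subfield of $\dQ(\zeta_{2^\infty})$, and every such subfield lies in $\dQ(\zeta_8)$. If $\chi=\chi^{-1}$, then $\chi=1$ and the image of $\bar\rho$ is a $2$-group. Both cases contradict admissibility.
\end{proof}

\begin{definition}
Put
\[
W\coloneqq\ker\Bigl(\rH^1(\Gamma_S,\ad^0)\to\bigoplus_{v\in S}\rH^1(\dQ_v,\ad^0)\Bigr).
\]
For $\sigma\in\Gamma_S$, define a linear functional $L_\sigma$ on $W$ by $L_\sigma(\psi)\coloneqq\tr(\psi(\sigma)\bar\rho(\sigma))$.
\end{definition}

The formula vanishes on coboundaries, so $L_\sigma$ is well-defined. The map $\sigma\mapsto L_\sigma$ is locally constant. Note that $L_\sigma=0$ if $\bar\rho(\sigma)$ is a scalar.

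\begin{proposition}\label{pr:functionals}
The functionals $L_\sigma$ for $\sigma\in\Gamma'_S$ span a space of dimension at least $h^1(\Gamma_S,\bar\rho)-7s-2$.
\end{proposition}

\begin{proof}
Take the two off-diagonal elementary matrices as a basis of $\ad^0/k$. In this basis, conjugation by $(\begin{smallmatrix}a&b\\c&d\end{smallmatrix})\in\SL_2(k)$ has the matrix $(\begin{smallmatrix}a^2&b^2\\c^2&d^2\end{smallmatrix})$. Thus $\ad^0/k$ is the Frobenius twist of $\bar\rho$, and $h^1(\Gamma_S,\ad^0/k)=h^1(\Gamma_S,\bar\rho)$. We have $h^1(\Gamma_S,k)=s$ by Kummer theory, hence $h^2(\Gamma_S,k)=s-1$ by the global Euler characteristic formula. Therefore,
\[
h^1(\Gamma_S,\ad^0)\geq h^1(\Gamma_S,\bar\rho)-(s-1).
\]
By local duality and the local Euler characteristic formula, $h^1(\dQ_v,\ad^0)$ is at most $6$ for odd $v$ and at most $9$ for $v=2$. It is at most $3$ for $v=\infty$. These bounds add up to $6s$, so
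\[
\dim W\geq h^1(\Gamma_S,\bar\rho)-7s+1.
\]

It remains to show that the common kernel of the $L_\sigma$ for $\sigma\in\Gamma'_S$ has dimension at most $3$. If $\psi$ lies in this kernel, then the lifting $(1+\varepsilon\psi)\bar\rho$ to $k[\varepsilon]/(\varepsilon^2)$ has the same trace on $\Gamma'_S$ as the trivial lifting. By Lemma \ref{le:irreducible} and \cite[Th\'eor\`eme~1]{Car94}, the two liftings are conjugate on $\Gamma'_S$. In other words, $\psi$ is killed by the composite
\[
\rH^1(\Gamma_S,\ad^0)\to\rH^1(\Gamma_S,\ad)\to\rH^1(\Gamma'_S,\ad).
\]
The first map has kernel of dimension at most $1$. The second has kernel $\rH^1(\dZ_2^\times,k)$, which has dimension $2$.
\end{proof}

\subsection{Modular curves}\label{ss:curves}

In this subsection, we define the multiplicity of $\bar\rho$. Let $U\subseteq\GL_2(\widehat\dZ)$ be the group of matrices that are upper triangular modulo $N$ and congruent to the identity modulo $3$. For an open subgroup $U'\subseteq U$, put
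\[
Y(U')\coloneqq\GL_2(\dQ)\backslash\bigl((\dC\setminus\dR)\times\GL_2(\dA^\infty)\bigr)/U'.
\]
It is a finite union of noncompact Riemann surfaces. Because of the condition at $3$, the group $\GL_2(\dQ)$ acts freely on $(\dC\setminus\dR)\times\GL_2(\dA^\infty)/U$. Hence $Y(U'')\to Y(U')$ is a covering with group $U'/U''$ whenever $U''$ is open and normal in $U'$.

Suppose that $U'$ differs from $U$ only at a finite set $Q$ of primes outside $S$. The Hecke operators $T_\ell,S_\ell$ for $\ell\notin S\cup Q$ act on the cohomology of $Y(U')$. We use the subscript $\fm$ for the localization at the maximal ideal of $\cO[T_\ell,S_\ell]_{\ell\notin S\cup Q}$ generated by $2$ and by lifts of $T_\ell-\tr\bar\rho(\mathrm{Frob}_\ell)$ and $S_\ell-1$. Since $\bar\rho$ is absolutely irreducible, the Eichler--Shimura isomorphism gives
\begin{equation}\label{eq:decomposition}
\rH^1(Y(U'),\cO)_\fm\otimes_\cO\ol\dQ_2\simeq\bigoplus_\pi\bigl((\pi^\infty)^{U'}\bigr)^{\oplus2}.
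\end{equation}
Here, after fixing $\dC\simeq\ol\dQ_2$, the sum is over the cuspidal automorphic representations $\pi$ of weight two whose Galois representation $\rho_\pi$ reduces to $\bar\rho$. We normalize $\rho_\pi$ so that $\rho_\pi(\mathrm{Frob}_\ell)$ has characteristic polynomial $X^2-T_\ell X+\ell S_\ell$. It is odd, de Rham with Hodge--Tate weights $\{0,1\}$, and compatible with the local Langlands correspondence at every prime \cite{Car86,Sai97}.

\begin{definition}
The \emph{multiplicity} $\mu(\bar\rho)$ is the rank of the free $\cO$-module $\rH^1(Y(U),\cO)_\fm$.
\end{definition}

By \eqref{eq:decomposition}, it does not depend on $k$ or $Q$. It is positive if $\bar\rho$ comes from a newform of weight two, trivial character, and level dividing $N$.

\begin{lem}\label{le:betti}
The rank of $\rH^1(Y(U),\dZ)$ is at most $2^{\omega(N)+3}N$.
\end{lem}

\begin{proof}
The index of $U$ in $\GL_2(\widehat\dZ)$ is at most $48\cdot2^{\omega(N)}N$. The components of $Y(U)$ are quotients of the upper half plane by torsion-free subgroups of $\PSL_2(\dZ)$, whose indices add up to half the index of $U$. A torsion-free subgroup of index $m$ is free of rank $1+m/6$, and this is at most $m/3$ since $m\geq6$.
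\end{proof}

\subsection{Deformations in characteristic zero}

In this subsection, we introduce a deformation ring and show that its generic fiber is finite. No information on its special fiber will be needed.

There are finitely many inertial types of irreducible representations of $\GL_2(\dQ_2)$ with a nonzero $U_2$-fixed vector. Thus we may fix a finite extension $L/\dQ_2$ such that $\rho_\pi$ is semistable over $L$ for every $\pi$ of weight two with $\pi_2^{U_2}\neq0$. Let $R_2^\Box$ be the universal lifting ring over $\cO$ of the restriction of $\bar\rho$ to $\Gal(\ol\dQ_2/\dQ_2)$. By \cite[Corollary~2.6.2]{Kis08}, there is an ideal $\mathfrak k\subseteq R_2^\Box$ such that a $\ol\dZ_2$-point of $R_2^\Box$ kills $\mathfrak k$ if and only if the corresponding representation is semistable over $L$ with Hodge--Tate weights $\{0,1\}$.

\begin{definition}\label{de:ring}
Consider the universal deformation ring over $\cO$ of $\bar\rho\colon\Gamma_S\to\GL_2(k)$, with no condition on the determinant, and choose a universal lifting $\rho^\univ$. Let $R$ be its quotient by the image of $\mathfrak k$ and by $\det\rho^\univ(c)+1$, where $c$ is a complex conjugation.
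\end{definition}

\begin{theorem}[\cite{Ope26}]\label{th:fm}
Let $\rho\colon\Gal(\ol\dQ/\dQ)\to\GL_2(\ol\dQ_2)$ be continuous, irreducible, odd, unramified outside finitely many primes, and de Rham at $2$ with distinct Hodge--Tate weights. Then $\rho$ is a Tate twist of the representation attached to a cuspidal eigenform.
\end{theorem}

The case of nonsolvable residual image was known earlier \cite{KW09,Kis09,Tun21}. Ordinary cases with solvable residual image are proved in \cite{All14,Tho26}.

\begin{lem}\label{le:finite}
The ring $R[1/2]$ is finite over $\cO[1/2]$. The quotient $R'$ of $R$ by its $2$-power torsion is finite over $\cO$.
\end{lem}

\begin{proof}
By Theorem \ref{th:fm}, every closed point of $\operatorname{Spec}R[1/2]$ comes from a newform of weight two, and is determined by it. The level of this newform is bounded. Indeed, at an odd prime in $S$, the Swan conductor is that of $\bar\rho$; and at $2$, the representation is semistable over $L$. Thus the Noetherian Jacobson ring $R[1/2]$ has finitely many closed points. Their residue fields are finite over $\cO[1/2]$, which gives the first assertion. Hence $R'$, if nonzero, is a complete local $\cO$-flat ring of dimension one. So $R'/2R'$ is finite, which gives the second assertion.
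\end{proof}

\section{Patching}\label{ss:3}

The goal of this section is the following theorem.

\begin{theorem}\label{th:multiplicity}
Let $\bar\rho\colon\Gamma_S\to\SL_2(k)$ be admissible with $\mu(\bar\rho)>0$. Then
\[
\mu(\bar\rho)\geq 2^{h^1(\Gamma_S,\bar\rho)-7s-2}.
\]
\end{theorem}

\subsection{An inequality of multiplicities}\label{ss:algebra}

In this subsection, we carry out the commutative algebra. Take an integer $h\geq1$. Put $\Lambda\coloneqq\cO[[y_1,y'_1,\dots,y_h,y'_h]]$. Let $\fy$ be the ideal generated by the $2h$ variables, and put $\fa\coloneqq(2)+\fy$.

\begin{proposition}\label{pr:patching}
Let $\mu,e,g$ be positive integers. Suppose that for every $n\geq1$ we are given
\begin{itemize}
  \item a finite local $\cO$-algebra $T_n$ with residue field $k$, whose maximal ideal is generated by $g$ elements;
  \item a nonzero finite free $\Lambda/\fa^n$-module $M_n$, with a homomorphism $T_n\to\End_\Lambda(M_n)$ of $\cO$-algebras;
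  \item for $1\leq i\leq h$, elements $\alpha_i,\beta_i\in\fm_{T_n}$ and $t_i,d_i\in T_n$, and a $T_n$-linear automorphism $w_i$ of $M_n$.
\end{itemize}
Put $D\coloneqq\prod_i(t_i^2-4d_i)$, and write $(\alpha,\beta)$ for the ideal generated by all $\alpha_i$ and $\beta_i$. Assume that
\begin{description}
  \item[(P1)] $y_i+y'_i=2\alpha_i+\beta_it_i$ and $y_iy'_i=\alpha_i^2+\alpha_i\beta_it_i+\beta_i^2d_i$ as operators on $M_n$;
  \item[(P2)] conjugation by $w_i$ exchanges $y_i$ with $y'_i$, and fixes $y_j$ and $y'_j$ for $j\neq i$;
  \item[(P3)] $\beta_i\in\fm_{T_n}^2+2T_n$;
  \item[(P4)] $2^e\in(D)+(\alpha,\beta)$;
  \item[(P5)] the $\cO$-module $D\cdot(M_n/\fy M_n)$ is generated by $2^h\mu$ elements.
\end{description}
Then $\mu\geq2^h$.
\end{proposition}

Note that the ranks of the $M_n$ are not assumed to be bounded.

\begin{proof}
Fix a nonprincipal ultrafilter on the positive integers. Let $\bT$ and $\bM$ be the ultraproducts of the $T_n$ and of the $M_n$. We keep the notation $\alpha_i,\beta_i,t_i,d_i,D,w_i$ for the resulting elements and operators. The ring $\bT$ is local with residue field $k$, and (P1)--(P4) hold for $(\bT,\bM)$. For (P3), this uses that $g$ is independent of $n$. Put
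\[
I\coloneqq(2)+(\alpha,\beta)\subseteq\bT,\qquad P\coloneqq\cO[[a_1,b_1,\dots,a_h,b_h]].
\]
We let $P$ act on each $\bM/I^j\bM$ by $a_i\mapsto\alpha_i$ and $b_i\mapsto\beta_i$. Put $\nu\coloneqq\dim_k\bM/I\bM$, which is positive by Nakayama's lemma applied to each $M_n$. We will show that $4^h\leq\nu\leq2^h\mu$.

\emph{Step 1: $\bM/I^j\bM$ is free over $P/\fm_P^j$ for every $j$.}
The module $\bM/\fa^j\bM$ is an ultraproduct of free modules over the finite local ring $\Lambda/\fa^j$, hence is free. So the $\fa$-adic completion $\widehat\bM$ is the completion of a free $\Lambda$-module, and is flat over $\Lambda$. It follows that the system of parameters
\[
2,\quad y_1+y'_1,\quad y_1y'_1,\quad\dots,\quad y_h+y'_h,\quad y_hy'_h
\]
of $\Lambda$ is a regular sequence on $\widehat\bM$. By (P1), its $2h+1$ members act as elements of $I$. An ideal with $2h+1$ generators that contains a regular sequence of length $2h+1$ on a module has no higher Koszul homology on that module \cite[Theorem~1.6.16]{BH98}. Thus the generators $2,\alpha_i,\beta_i$ of $I$ have vanishing first Koszul homology on $\widehat\bM$. By \cite[\S9, no.~7, Th\'eor\`eme~1]{Bou80}, the natural map
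\[
(\widehat\bM/I\widehat\bM)[X_0,\dots,X_{2h}]\to\bigoplus_{j\geq0}I^j\widehat\bM/I^{j+1}\widehat\bM
\]
is then an isomorphism. Neither of these two results requires a finiteness hypothesis. Hence $\widehat\bM/I^j\widehat\bM$ is free over $P/\fm_P^j$.

By (P1), the operators $y_i^2$ and $y_i'^2$ vanish on $\bM/(\alpha,\beta)\bM$. Hence
\begin{equation}\label{eq:nilpotent}
\fy^{2h+1}\bM\subseteq(\alpha,\beta)\bM,
\end{equation}
and likewise for $\widehat\bM$. Therefore $\bM/I^j\bM=\widehat\bM/I^j\widehat\bM$, and the claim follows.

\emph{Step 2: $\nu$ is finite.}
Take $j>e(2h+1)$, and put $C\coloneqq\bM/((2^j)+(\alpha,\beta))\bM$. By Step 1, it is free of rank $\nu$ over $\cO/2^j$. By (P4), we have $2^e(C/\fy C)\subseteq D(C/\fy C)$, and the latter is a finite group by (P5). By \eqref{eq:nilpotent}, the $\fy$-adic filtration on $C$ has at most $2h+1$ nonzero graded pieces. Each of them is a quotient of a finite sum of copies of $C/\fy C$. Thus $2^{e(2h+1)}C$ is finite, which forces $\nu<\infty$.

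Consequently, $M_\infty\coloneqq\varprojlim_j\bM/I^j\bM$ is a free $P$-module of rank $\nu$. It carries the actions of $\bT$, $y_i$, $y'_i$, and $w_i$. Let $B$ be the $P$-subalgebra of $\End_P(M_\infty)$ generated by $\bT$. It is commutative, and finite and torsion-free over $P$. It is local with residue field $k$, because its image in $\End(M_\infty/IM_\infty)$ is a quotient of $\bT$. Let $\fq\subseteq P$ be the prime ideal generated by the $a_i$ and $b_i$. As $\fq B_\fq$ lies in the Jacobson radical of $B_\fq$, condition (P4) shows that
\begin{equation}\label{eq:unit}
D\in B_\fq^\times.
\end{equation}

\emph{Step 3: $\nu\geq4^h$.}
Put $z_i\coloneqq y_i-y'_i$. By (P1), we have
\[
z_i^2=\beta_i^2(t_i^2-4d_i).
\]
By \eqref{eq:unit}, $z_i$ is therefore invertible on $M_\infty\otimes_P\Frac P$. Take a minimal prime $\fp$ of $B$. Then $\fp\cap P=0$, so $M_\infty\otimes_B\Frac(B/\fp)$ is a nonzero vector space over a field of characteristic zero, on which the $z_i$ are commuting automorphisms. By (P2), their set of joint eigenvalues is stable under all $2^h$ changes of signs. So this space has dimension at least $2^h$. By the associativity formula \cite[Theorem~14.7]{Mat86}, the Hilbert--Samuel multiplicity satisfies $\mathrm e(\fm_B,M_\infty)\geq2^h$.

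By (P3), after changing each $\beta_i$ by a multiple of $2$, the ideal $IB$ is generated by a system of parameters of $B$ with $h$ members in $\fm_B^2$. By \cite[Theorem~14.9]{Mat86}, we obtain
\[
\nu=\length(M_\infty/IM_\infty)\geq2^h\cdot\mathrm e(\fm_B,M_\infty)\geq4^h.
\]

\emph{Step 4: $\nu\leq2^h\mu$.}
The generators in (P5) give $2^h\mu$ elements whose $\cO$-span is dense in $D\cdot(M_\infty/\fy M_\infty)$. This span is compact, hence equal to $D\cdot(M_\infty/\fy M_\infty)$. Put $M\coloneqq(M_\infty)_\fq$. By \eqref{eq:unit}, $M/\fy M$ is a localization of $D\cdot(M_\infty/\fy M_\infty)[1/2]$. Hence
\[
\length_{P_\fq}(M/\fy M)\leq2^h\mu.
\]
By (P1), each $y\in\{y_i,y'_i\}$ satisfies an equation $y^2=u_1y-u_2$ on $M$, with $u_1\in\fq B$ and $u_2\in\fq^2B$. By induction, $y^mM\subseteq\fq^{m-1}M$ for all $m\geq1$, so $\fy^{j+2h}M\subseteq\fq^jM$ for all $j$. Now $M$ is free of rank $\nu$ over the regular local ring $P_\fq$ of dimension $2h$, and $\fy$ has $2h$ generators. Thus
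\[
\nu\binom{j+2h-1}{2h}=\length(M/\fq^jM)\leq\length(M/\fy^{j+2h}M)\leq2^h\mu\binom{j+4h-1}{2h}.
\]
Letting $j\to\infty$, we obtain $\nu\leq2^h\mu$. Together with Step 3, this gives $\mu\geq2^h$.
\end{proof}

\subsection{Auxiliary primes}

In this subsection, we choose the primes at which the level will be raised. From now on, we put $h\coloneqq h^1(\Gamma_S,\bar\rho)-7s-2$. We assume $h\geq1$, since Theorem \ref{th:multiplicity} is trivial otherwise.

\begin{lem}\label{le:elements}
There exist $\sigma_1,\dots,\sigma_h\in\Gamma'_S$ such that $L_{\sigma_1},\dots,L_{\sigma_h}$ are linearly independent and $\prod_i\disc\rho^\univ(\sigma_i)$ is invertible in $R[1/2]$.
\end{lem}

\begin{proof}
By Proposition \ref{pr:functionals}, we can find $\sigma_i$ satisfying the first condition. This condition is open, and implies that $\bar\rho(\sigma_i)$ is not a scalar. By Lemma \ref{le:finite}, it suffices to show the following for each of the finitely many $\ol\dZ_2$-points $\rho$ of $R$: if $\disc\rho$ vanishes on a neighborhood of $\sigma$ in $\Gamma'_S$, then $\bar\rho(\sigma)$ is a scalar.

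Let $G$ be the Zariski closure of $\rho(\Gamma'_S)$, which is reductive by Lemma \ref{le:irreducible}. By assumption, $\disc$ vanishes on the coset $\rho(\sigma)G^\circ$. In characteristic zero, this coset contains the semisimple part of $\rho(\sigma)$, which must then be a scalar. Hence $\disc$ vanishes on $G^\circ$. As semisimple elements are dense in $G^\circ$, the group $G^\circ$ consists of scalars. So $\rho(\sigma)$ is a scalar, and so is $\bar\rho(\sigma)$.
\end{proof}

\begin{proposition}\label{pr:primes}
There is an integer $e\geq1$ such that for every $n\geq1$, there exist distinct primes $q_1,\dots,q_h\notin S$, with Frobenius elements $\phi_i\in\Gal(\ol\dQ/\dQ)$, satisfying
\begin{enumerate}
  \item $q_i\equiv1\bmod4^n$;
  \item $L_{\phi_1},\dots,L_{\phi_h}$ are linearly independent; in particular, no $\bar\rho(\phi_i)$ is a scalar;
  \item $\prod_i\disc\rho^\univ(\phi_i)$ divides $2^e$ in $R$.
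\end{enumerate}
\end{proposition}

\begin{proof}
Take $\sigma_i$ as in Lemma \ref{le:elements}. By the Chebotarev density theorem, we may choose distinct $q_i$, and $\phi_i$ whose image in $\Gamma_S$ is as close to $\sigma_i$ as we wish. This gives (1) and (2).

For (3), the element $\prod_i\disc\rho^\univ(\sigma_i)$ divides some power $2^{e_0}$ in $R'$. By Lemma \ref{le:finite}, the topology of $R'$ is $2$-adic. So we may arrange that $\prod_i\disc\rho^\univ(\phi_i)$ is congruent to this element modulo $2^{e_0+1}R'$, and then it also divides $2^{e_0}$ in $R'$. As $R$ is Noetherian, the kernel of $R\to R'$ is killed by some $2^{e_1}$ with $e_1\geq1$. We take $e=e_0+e_1$.
\end{proof}

\subsection{Auxiliary levels}

In this subsection, we construct the data of Proposition \ref{pr:patching} and prove Theorem \ref{th:multiplicity}. Suppose that $\mu\coloneqq\mu(\bar\rho)>0$. Fix $n\geq1$, and take $Q=\{q_1,\dots,q_h\}$ and $\phi_i$ from Proposition \ref{pr:primes}. We
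\begin{itemize}
  \item let $\Delta_i$ be the quotient of $\dF_{q_i}^\times$ of order $2^n$, and put $\Delta\coloneqq\prod_i\Delta_i^2$;
  \item let $U_0(Q)\subseteq U$ be the subgroup of matrices that are upper triangular modulo every $q_i$;
  \item let $U_1(Q)$ be the kernel of the surjection $U_0(Q)\to\Delta$ given by the diagonal entries;
  \item put $H_j\coloneqq\rH^1(Y(U_j(Q)),\cO)_\fm$ for $j=0,1$, and write $\langle x,x'\rangle_i$ for the action of $(x,x')\in\Delta_i^2$ on $H_1$;
  \item let $\dT\subseteq\End_\cO(H_1)$ be the $\cO$-algebra generated by $T_\ell$ and $S_\ell$ for $\ell\notin S\cup Q$.
\end{itemize}
By \eqref{eq:decomposition}, $H_1$ is nonzero, and $\dT$ is a reduced local finite flat $\cO$-algebra with residue field $k$. By \cite[Th\'eor\`eme~2]{Car94}, there is a lifting $\rho\colon\Gamma_{S\cup Q}\to\GL_2(\dT)$ of $\bar\rho$ that specializes to $\rho_\pi$ for each $\pi$ contributing to $H_1$.

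\begin{lem}\label{le:free}
The $\cO[\Delta]$-module $H_1$ is free. Its module of $\Delta$-coinvariants is isomorphic to $H_0$, compatibly with the Hecke operators.
\end{lem}

\begin{proof}
On $\rH^0(Y(U_j(Q)),\cO)$, the operator $T_\ell$ is $\ell+1$ times a permutation, hence is zero modulo $2$. Since $\tr\bar\rho$ is not identically zero, the localization of $\rH^0$ at $\fm$ vanishes. As the curves are noncompact, the localized cohomology with coefficients in $\cO$ or $k$ is concentrated in degree one. The Hochschild--Serre spectral sequence then gives
\[
H_1^\Delta=H_0,\qquad\rH^1(\Delta,H_1/2H_1)=\rH^2(Y(U_0(Q)),k)_\fm=0.
\]
Since $\Delta$ is a $2$-group, the second equality implies that $H_1/2H_1$ is free over $k[\Delta]$. As $H_1$ is free over $\cO$, it is free over $\cO[\Delta]$. Finally, the norm map identifies the coinvariants of a free module with its invariants.
\end{proof}

Consider the decomposition group at $q_i$ containing $\phi_i$. Choose an element $\tau_i$ of its inertia subgroup that generates the maximal pro-$2$ quotient. As $\bar\rho$ is unramified at $q_i$, the image of inertia under $\rho$ is topologically generated by $\rho(\tau_i)$, and
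\begin{equation}\label{eq:tame}
\rho(\phi_i)\rho(\tau_i)\rho(\phi_i)^{-1}=\rho(\tau_i)^{q_i}.
\end{equation}
Suppose that $\pi$ contributes an eigenvector to $H_1\otimes\ol\dQ_2$ on which $\Delta_i^2$ acts by $(\chi,\chi')$. Then $\pi_{q_i}$ is a subquotient of a principal series induced from two characters whose restrictions to the units are $\chi$ and $\chi'$. By local-global compatibility, there is a generator $\delta_i$ of $\Delta_i$, independent of $\pi$, such that $\rho_\pi(\tau_i)$ has eigenvalues $\chi(\delta_i)$ and $\chi'(\delta_i)$. We make $H_1$ a $\Lambda$-module by
\[
y_i\mapsto\langle\delta_i,1\rangle_i-1,\qquad y'_i\mapsto\langle1,\delta_i\rangle_i-1.
\]
Put $X_i\coloneqq\rho(\tau_i)-1$. Then, as operators on $H_1$, we have
\begin{equation}\label{eq:charpoly}
\tr X_i=y_i+y'_i,\qquad\det X_i=y_iy'_i.
\end{equation}

Put $t_i\coloneqq\tr\rho(\phi_i)$ and $d_i\coloneqq\det\rho(\phi_i)$. Let $J\subseteq\fm_\dT$ be the ideal generated by the entries of the matrices $\rho(\tau_i)^{q_i-1}-1$. By \eqref{eq:tame}, $X_i$ commutes with $\rho(\phi_i)$ modulo $J$. Since $\bar\rho(\phi_i)$ is not a scalar, $\rho(\phi_i)$ has a cyclic vector, so its centralizer over $\dT/J$ has the basis $1,\rho(\phi_i)$. Thus we can choose $\alpha_i,\beta_i\in\fm_\dT$ such that
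\begin{equation}\label{eq:alphabeta}
X_i\equiv\alpha_i+\beta_i\rho(\phi_i)\mod J.
\end{equation}
The next lemma is the place where the cohomology classes in $W$ are used.

\begin{lem}\label{le:square}
We have $\beta_i\in\fm_\dT^2+2\dT$ for every $i$.
\end{lem}

\begin{proof}
We have to show that every homomorphism $\theta\colon\dT\to k[\varepsilon]/(\varepsilon^2)$ of $\cO$-algebras kills $\beta_i$. Write $\theta\circ\rho=(1+\varepsilon\xi)\bar\rho$, where $\xi$ is a cocycle of $\Gamma_{S\cup Q}$ with values in $\ad$. Write $\theta(\alpha_i)=\varepsilon\alpha'_i$ and $\theta(\beta_i)=\varepsilon\beta'_i$. Since $\theta(\rho(\tau_i))^2=1$, we have $\theta(J)=0$. Hence \eqref{eq:alphabeta} gives
\[
\xi(\tau_i)=\alpha'_i+\beta'_i\bar\rho(\phi_i).
\]
Take $\psi\in W$, and form the cup product $\xi\cup\psi\in\rH^2(\dQ,k)=\mathrm{Br}(\dQ)[2]\otimes k$ using the trace pairing. Its local invariant vanishes at the places in $S$, where $\psi$ is trivial. It also vanishes outside $S\cup Q$, where both classes are unramified. At $q_i$, the class $\psi$ is unramified, so the invariant is
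\[
\tr\bigl(\xi(\tau_i)\psi(\phi_i)\bigr)=\alpha'_i\tr\psi(\phi_i)+\beta'_iL_{\phi_i}(\psi)=\beta'_iL_{\phi_i}(\psi).
\]
By the reciprocity law, $\sum_i\beta'_iL_{\phi_i}(\psi)=0$ for every $\psi\in W$. By Proposition \ref{pr:primes}(2), all $\beta'_i$ are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:multiplicity}]
Put $M_n\coloneqq H_1/\fa^nH_1$, and let $T_n$ be the image of $\dT$ in $\End(M_n)$. Since $(1+y)^{2^n}-1\in(2,y)^{n+1}$, the ring $\Lambda/\fa^n$ is a quotient of $\cO[\Delta]$. By Lemma \ref{le:free}, $M_n$ is a nonzero free $\Lambda/\fa^n$-module. As $\dT$ is generated by traces and determinants of $\rho$, its tangent space modulo $2$ embeds into $\rH^1(\Gamma_{S\cup Q},\ad)$. So $\fm_{T_n}$ is generated by $g\coloneqq1+h^1(\Gamma_S,\ad)+4h$ elements. We now check the five conditions of Proposition \ref{pr:patching} for the images of $\alpha_i,\beta_i,t_i,d_i$.

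For (P1), the Cayley--Hamilton identity and \eqref{eq:charpoly} show that the entries of $X_i^m$ send $H_1$ into $\fa^{m-1}H_1$. It follows that $(1+X_i)^{2^n}=1$ over $T_n$. Since $2^n$ divides $q_i-1$, the ideal $J$ maps to zero in $T_n$. Now (P1) follows from \eqref{eq:charpoly} by taking the trace and the determinant of \eqref{eq:alphabeta}.

For (P2), write $q=q_i$, $u(x)=(\begin{smallmatrix}1&x\\0&1\end{smallmatrix})$, and $w=(\begin{smallmatrix}0&1\\1&0\end{smallmatrix})$. Let $w_i\coloneqq\sum_{x\in\dF_q}u(x)w$ be the Hecke operator of the double coset of $w$ at $q$. It commutes with $\dT$ and with $\Delta_j^2$ for $j\neq i$, and it satisfies $w_i\langle x,x'\rangle_i=\langle x',x\rangle_iw_i$. The identity
\[
wu(x)w=u(x^{-1})\,w\diag(x,-x^{-1})\,u(x^{-1}),\qquad x\in\dF_q^\times,
\]
gives
\[
w_i^2=q+w_i\sum_{x\in\dF_q^\times}\langle x,-x^{-1}\rangle_i.
\]
Each element of $\Delta_i^2$ that occurs in the sum occurs $(q-1)/2^n$ times. As $q\equiv1\bmod4^n$, we obtain $w_i^2=1$ on $M_n$. So $w_i$ is an automorphism of $M_n$ satisfying (P2).

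Condition (P3) is Lemma \ref{le:square}.

For (P4), note that every specialization $\rho_\pi$ of $\rho$ is odd, and semistable over $L$ with Hodge--Tate weights $\{0,1\}$. As $\dT$ is reduced and $\cO$-flat, every lifting of $\bar\rho$ conjugate to $\rho$ satisfies the relations in Definition \ref{de:ring}. By \eqref{eq:alphabeta}, the representation $\rho$ becomes unramified at $Q$ over $T_n/(\alpha,\beta)$. Thus it defines a homomorphism $R\to T_n/(\alpha,\beta)$, which sends $\prod_i\disc\rho^\univ(\phi_i)$ to $D$. Now (P4) follows from Proposition \ref{pr:primes}(3).

For (P5), Lemma \ref{le:free} gives $M_n/\fy M_n\simeq H_0/2^nH_0$. On this module, $D$ acts as
\[
D'\coloneqq\prod_i\bigl(q_it_i^2-(q_i+1)^2d_i\bigr).
\]
Suppose that $\pi$ contributes to $H_0$. Then each $\pi_{q_i}$ is either an unramified principal series or an unramified twist of the Steinberg representation. In the latter case, the eigenvalues of $\rho_\pi(\phi_i)$ have ratio $q_i^{\pm1}$, so $D'$ kills the contribution of $\pi$. If $\pi$ is unramified at every $q_i$, then $\dim(\pi^\infty)^{U_0(Q)}=2^h\dim(\pi^\infty)^U$. By \eqref{eq:decomposition}, the free $\cO$-module $D'H_0$ therefore has rank at most $2^h\mu$, which gives (P5).

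The integers $\mu,e,g$ do not depend on $n$. Hence Proposition \ref{pr:patching} applies, and gives $\mu\geq2^h$.
\end{proof}

\section{Ranks}\label{ss:4}

\subsection{Admissible reductions and semistable abelian varieties}

In this subsection, we prove Theorem \ref{th:moment}, Theorem \ref{th:newform}(1), and Theorem \ref{th:semistable}.

\begin{proof}[Proof of Theorem \ref{th:moment}]
Take $k$ large enough that all the finitely many $\bar\rho$ in the sum are defined over it. Each of them has $\mu(\bar\rho)>0$, and nonisomorphic representations give distinct maximal ideals $\fm$. By Theorem \ref{th:multiplicity} and Lemma \ref{le:betti}, we have
\[
\sum_{\bar\rho}2^{h^1(\Gamma_S,\bar\rho)}\leq2^{7s+2}\sum_{\bar\rho}\mu(\bar\rho)\leq2^{7\omega(N)+23}\cdot2^{\omega(N)+3}N.\qedhere
\]
\end{proof}

\begin{lem}\label{le:descent}
Let $f$ be a newform of weight two on $\Gamma_0(N)$. For every embedding $\iota\colon K_f\to\ol\dQ_2$ and every number field $F$, we have $r(f)\leq h^1(\Gamma_{F,S},\bar\rho_{f,\iota})$.
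\end{lem}

\begin{proof}
After an isogeny, we may assume that the ring of integers of $K_f$ acts on $A_f$. Let $\lambda$ be the prime of $K_f$ induced by $\iota$, with completed ring of integers $O_\lambda$, and let $T_\lambda$ be the $\lambda$-adic Tate module. By Kummer theory, the finitely generated $O_\lambda$-module $\rH^1(\Gamma_{F,S},T_\lambda)$ has rank at least $r(f)$. Its reduction modulo $\lambda$ embeds into $\rH^1(\Gamma_{F,S},T_\lambda/\lambda T_\lambda)$. Finally, $h^1$ does not decrease under semisimplification.
\end{proof}

Put $F\coloneqq\dQ(\zeta_8)$ for the rest of the article. This field has class number one, and it has a single prime above $2$, whose residue field is $\dF_2$. Hence a character of $\Gal(\ol\dQ/F)$ of odd order is unramified above $2$, and is determined by its restrictions to the inertia groups at the odd primes.

If $\bar\rho_{f,\iota}$ is not admissible, then its restriction to $\Gamma_{F,S}$ is of the form $\bar\chi\oplus\bar\chi^{-1}$, where $\bar\chi$ has odd order. At an odd prime whose square does not divide $N$, inertia acts unipotently on the $2$-adic Tate module of $A_f$. So $\bar\chi$ can ramify only above the $\omega_2(N)$ remaining odd primes.

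\begin{proof}[Proof of Theorem \ref{th:newform}(1)]
If some $\bar\rho_{f,\iota}$ is admissible, then the bound follows from Theorem \ref{th:moment} and Lemma \ref{le:descent}, applied over $\dQ$. Otherwise, we have $\omega_2(N)=0$, so $\bar\chi=1$. Then $\bar\rho_{f,\iota}$ is a semisimple representation of a $2$-group, hence trivial. Lemma \ref{le:descent} now gives $r(f)\leq2s\leq2\omega(N)+6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:semistable}]
By \cite[Theorems~2.1 and 4.4]{Rib92} and Serre's modularity conjecture \cite{KW09,Kis09}, $A$ is isogenous to a power of $A_f$ for a newform $f$ of weight two, say of level $N$. By semistability and \cite{Car86}, the character of $f$ is everywhere unramified, hence trivial; $N$ is squarefree; and $N_A=N^{\dim A}$. Since $N\geq11$, we have $26\leq7.6\log_2N$. We also have $\omega(N)\leq\log_2N$. By Theorem \ref{th:newform}(1),
\[
\rank A(\dQ)=r(f)\cdot\dim A\leq16.6\log_2N_A\leq24\log N_A.\qedhere
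\]
\end{proof}

\subsection{Reductions that are not admissible}

In this subsection, we treat the remaining newforms by a class number estimate. We use all the embeddings $\iota$ at once, which compensates for the degree of the field cut out by $\bar\chi$.

\begin{proof}[Proof of Theorem \ref{th:newform}(2)]
By part (1), we may assume that no $\bar\rho_{f,\iota}$ is admissible. Take a number field $E\supseteq K_f$ containing sufficiently many roots of unity. For each embedding $\iota\colon E\to\ol\dQ_2$, we can then choose a character $\chi_\iota\colon\Gamma_{F,S}\to E^\times$ of odd order such that the restriction of $\bar\rho_{f,\iota}$ to $\Gamma_{F,S}$ is the reduction of $\iota\chi_\iota\oplus\iota\chi_\iota^{-1}$.

We first count these characters. Let $v$ be an odd prime of $F$, and $\tau$ an element of the inertia group at $v$ whose profinite order is odd. By \cite{Car86}, the trace of $\tau$ on the $2$-adic representation attached to $(f,\iota)$ is $\iota(t)$, for an element $t\in K_f$ independent of $\iota$. The eigenvalues of $\tau$ are roots of unity of odd order, so they are determined by their reductions. Thus $\chi_\iota(\tau)+\chi_\iota(\tau)^{-1}=t$. Such elements $\tau$ surject onto every quotient of odd order of the inertia group. So the restriction of $\chi_\iota$ to this group is independent of $\iota$, up to inversion. As $\chi_\iota$ can ramify only at a fixed set of at most $4\omega_2(N)$ primes of $F$, there are at most $c\coloneqq16^{\omega_2(N)}$ distinct characters $\chi_\iota$.

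Hence one character $\chi$, say of order $m$, equals $\chi_\iota$ for at least $[E:\dQ]/c$ embeddings $\iota$. Let $F'/F$ be the cyclic extension of degree $m$ that it cuts out. These embeddings have at least $\varphi(m)/c$ distinct restrictions to $\dQ(\zeta_m)$. So the reductions of $\iota\chi$ give at least $\varphi(m)/c$ distinct characters $\bar\chi\colon\Gal(F'/F)\to\ol\dF_2^\times$. For each of them, Lemma \ref{le:descent} gives
\[
r(f)\leq h^1(\Gamma_{F,S},\bar\chi)+h^1(\Gamma_{F,S},\bar\chi^{-1}).
\]
We sum these inequalities. Since $m$ is odd, Shapiro's lemma and Kummer theory yield
\[
\frac{\varphi(m)}{c}\,r(f)\leq2h^1(\Gamma_{F',S},\dF_2)\leq2\bigl(4ms+\log_2|\mathrm{Cl}(F')|\bigr).
\]
The conductor of $\chi$ divides $N$, because the Artin conductor does not increase under reduction. Hence $m\leq N^4$, and the discriminant of $F'$ is at most $(2^8N^4)^m$. By Minkowski's bound, $\log|\mathrm{Cl}(F')|\ll m\log N$. Therefore,
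\[
r(f)\ll c\cdot\frac{m}{\varphi(m)}\log N\ll16^{\omega_2(N)}\log N\log\log N.
\]
The last assertion follows from $\omega_2(N)\leq\omega(N)\ll\log N/\log\log N$.
\end{proof}

\end{document}
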